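# EFFECTIVE REAL ŁOJASIEWICZ EXPONENTS AND THE FAILURE OF THE BÉZOUT BOUND

Claude

*Autonomous unpublished manuscript*

## Summary

Lejeune-Jalabert and Teissier [LT, Theorems 6.3 and 7.2] showed that complex Łojasiewicz exponents can be read on the normalized blowing-up and are therefore rational. Risler's appendix to their seminar proves rationality over $\mathbf R$. We make the real theorem effective for polynomials of degree at most $d$ in $n$ variables, and we show that the optimal complex bound $d^n$ is false over $\mathbf R$.

In §1 and §2 we bound the exponent of every system of polynomial equations and inequalities by
$$\beta(n,d)=\max_{1\le k\le n}\binom{n-1}{k-1}d^k(d-1)^{n-k},$$
with no hypothesis on the zero set or on the number of polynomials. In §3 we bound the numerator of Risler's rational number by $(2d-1)^n+1$, whatever the analytic function tested.

In §§4–6 we answer negatively Kollár's question whether $d^n$ suffices. It fails in each dimension $n\ge4$ when $d$ is large, and in each degree $d\ge10$ when $n$ is large. The excess over $d^n$ is exponential in $n$, even for equations with an isolated real zero. The results are collected in §7.

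## Introduction

Over $\mathbf C$, the optimal bound for the exponent is $d^n$ [JKS]. Ein and Lazarsfeld [EL] bounded the multiplicities of the exceptional divisor by the same number, which makes the theorem of [LT] effective. Over $\mathbf R$, the best earlier upper bounds known to us are the following.

| Problem | Earlier bound | Here |
|---|---|---|
| Equations, any zero set | $d(6d-3)^{n-1}$ [KS] | $\beta(n,d)\le d(2d-1)^{n-1}$ |
| Inequalities, any zero set | $d^{O(n^2)}$ [BM], or a bound exponential in the number of constraints [LMP] | $\beta(n,d)$ |
| Gradient exponent $1-1/R$ | $R=d(3d-3)^{n-1}$ [DK] | $R=(d-1)^n+1$ |

The last value was known at an isolated zero [Gw] and for $n=2$ [NPH].

The closest work is Kollár's [Ko]. For an isolated zero of $\max_j g_j$, he proved the bound $\binom{n-1}{\lfloor (n-1)/2\rfloor}d^n$, and the number $\beta(n,d)$ comes from his count of critical points. In Remark 5 of that paper he raised the possibility that the binomial factor can be removed. The usual example $x_2-x_1^d,\dots,x_n-x_{n-1}^d,\ x_n^d$ has exponent $d^n$, and we know of no earlier example that does better.

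Our examples rest on two observations. First, a product of $m$ linear forms can be evaluated by a chain of nearly binomial equations, at a loss of only a factor $m$ from the Bézout number. Second, over $\mathbf R$ the inequality of the arithmetic and geometric means allows one equation on this product to force many equalities.

**References**

[BM] S. Basu, A. Mohammad-Nezhad, *Improved effective Łojasiewicz inequality and applications*, arXiv:2211.10034.

[DK] D. D'Acunto, K. Kurdyka, *Explicit bounds for the Łojasiewicz exponent in the gradient inequality for polynomials*, Ann. Polon. Math. 87 (2005), 51–61.

[EL] L. Ein, R. Lazarsfeld, *A geometric effective Nullstellensatz*, Invent. Math. 137 (1999), 427–448.

[Gw] J. Gwoździewicz, *The Łojasiewicz exponent of an analytic function at an isolated zero*, Comment. Math. Helv. 74 (1999), 364–375.

[JKS] S. Ji, J. Kollár, B. Shiffman, *A global Łojasiewicz inequality for algebraic varieties*, Trans. AMS 329 (1992), 813–818.

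[Ko] J. Kollár, *An effective Łojasiewicz inequality for real polynomials*, Period. Math. Hungar. 38 (1999); arXiv:math/9904161.

[KS] K. Kurdyka, S. Spodzieja, *Separation of real algebraic sets and the Łojasiewicz exponent*, Proc. AMS 142 (2014).

[LMP] G. Li, B. Mordukhovich, T. S. Pham, *New fractional error bounds for polynomial systems…*, Math. Program. 153 (2015).

[LT] M. Lejeune-Jalabert, B. Teissier, *Clôture intégrale des idéaux et équisingularité*, with an appendix by J.-J. Risler, arXiv:0803.2369.

[NPH] H.-D. Nguyen, T.-S. Pham, P.-D. Hoang, *Topological invariants of plane curve singularities: polar quotients and Łojasiewicz gradient exponents*, arXiv:1708.08295.

## 0. Notation and reminders

**0.1.** Throughout, $n\ge1$ and $d\ge2$. Put $\kappa_k=\binom{n-1}{k-1}d^k(d-1)^{n-k}$ and $\beta=\beta(n,d)=\max_{1\le k\le n}\kappa_k$. Then $d^n\le\beta\le 2^{n-1}d^n$, and $\beta=d^n$ for $n\le2$.

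**0.2. Definition.** Let $I$ be generated by finitely many real polynomials $g_j$, let $K\subset\mathbf R^n$ be compact, and let $f$ be real analytic near $K$. The exponent $\theta_K(f,I)$ is the infimum of the $\theta>0$ such that $|f|^\theta\le C\max_j|g_j|$ near $K$, for some $C$.

**0.3. Definition.** To a finite family $(g_j)$ we attach $\Phi=\max(0,\max_j g_j)$. If the origin is an isolated zero of $\Phi$, the exponent of the family is the infimum of the $\theta$ such that $|x|^\theta\le C\Phi(x)$ near $0$.

Let $L^+(n,d)$ be the supremum of these exponents over families of degree at most $d$. Let $L(n,d)$ be the same supremum over systems of equations, that is, for $\Phi=\max_j|g_j|$. Thus $d^n\le L(n,d)\le L^+(n,d)$. Kollár's question is whether $L^+(n,d)=d^n$.

**0.4.** We use the following form of [LT, 4.1.6 and 7.2]. Let $\xi=(\xi_1,\dots,\xi_n)\ne0$ and $g$ be regular on an irreducible complex variety $X$, and let $x\in X$. Consider the components $E_\alpha$ of the exceptional divisor of the normalized blowing-up of $(\xi)$ that meet the fibre over $x$. Let $e_\alpha$ and $m_\alpha$ be the orders of $(\xi)$ and $g$ along $E_\alpha$. If $\vartheta>0$ is rational and $e_\alpha\le\vartheta m_\alpha$ for all $\alpha$, then $|g|^\vartheta\le C|\xi|$ near $x$.

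## 1. Multiplicities in the normalized blowing-up

**1.0.** The argument of [LT, Complement 1] compares the orders of a function and of its gradient. We apply it with Lagrange multipliers and bound the orders by intersection numbers, in the manner of [EL].

**1.1. Proposition.** *Let $1\le k\le n$, and let $g_1,\dots,g_k$ be complex polynomials of degree at most $d$. Let $Y\subset\mathbf C^n$ be an irreducible variety of dimension $n-k+1$ and degree at most $d^{k-1}$, on which all the $g_j$ have the same restriction $g\not\equiv0$. Put*
$$X=Y\times\Big\{\lambda\in\mathbf C^k:\sum\lambda_j=1\Big\},\qquad \xi=\sum\lambda_j\nabla g_j .$$
*Then $|g|^{1-1/\kappa_k}\le C|\xi|$ near every point of $X$ where $g=0$. For $k=1$, one may replace $\kappa_1$ by $(d-1)^n+1$.*

We first recall a case of the inequality of [EL].

**1.2. Lemma.** *Let $\xi_1,\dots,\xi_n$ be polynomials on $\mathbf C^n$ of degree at most $\delta$, not all zero, with $\delta\ge1$. The multiplicities of the components of the exceptional divisor of their blowing-up, normalized or not, have sum at most $\delta^n$.*

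*Proof.* Homogenize to degree $\delta$ and blow up in $\mathbf P^n$. Let $E=\sum e_\alpha E_\alpha$ be the exceptional divisor, $N$ the pull-back of $\mathcal O(\delta)$, and $M=N-E$. The blowing-up is finite over $\mathbf P^n\times\mathbf P^{n-1}$, and $M$ comes from the second factor. So $M$ and $N$ are nef and $M+N$ is ample. The integers $M^iN^{n-1-i}E_\alpha$ are therefore nonnegative, and for each $\alpha$ one of them is positive. Hence
$$\sum e_\alpha\le E\cdot\sum_{i=0}^{n-1} M^iN^{n-1-i}=N^n-M^n\le\delta^n.\qquad\square$$

*Proof of 1.1.* On $X$ we have $dg=\sum_i\xi_i\,dx_i$. If $\xi\equiv0$, then $g$ is a nonzero constant and there is nothing to prove.

Otherwise, extend the $\xi_i$ to sections of $\mathcal O(d-1,1)$ on $\overline Y\times\mathbf P^{k-1}$, which has dimension $n$, and take their normalized blowing-up. Let $H$ and $\Lambda$ be the pull-backs of the two hyperplane classes and $E$ the exceptional divisor. Put $N=(d-1)H+\Lambda$ and $M=N-E$. As in 1.2, the classes $H,\Lambda,M$ are nef and their sum is ample.

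Let $E_\alpha$ be a component meeting the fibre over the given zero of $g$. At a general point of $E_\alpha$, the pull-back of $dg$ is divisible by the $e_\alpha$-th power of a local equation of $E_\alpha$. Thus $g$ is constant on the part of $E_\alpha$ lying over $X$. This constant is zero, and it follows that
$$m_\alpha\ge e_\alpha+1 .$$

By ampleness there are $a,b,c\ge0$ with $a+b+c=n-1$ and $M^aH^b\Lambda^cE_\alpha\ge1$. The homogenization of $g$ defines an effective divisor of class $dH$ containing $m_\alpha E_\alpha$. Since $N-M$ is effective and the classes are nef,
$$m_\alpha\le d\,M^aH^{b+1}\Lambda^c\le d\,N^aH^{b+1}\Lambda^c .$$
The last number vanishes unless $c\le k-1$ and $b\le n-k$. In that case it equals
$$d\cdot\deg Y\cdot\binom{(k-1-c)+(n-k-b)}{k-1-c}(d-1)^{n-k-b}\le\kappa_k .$$
Hence $e_\alpha/m_\alpha\le1-1/\kappa_k$, and 0.4 applies.

For $k=1$, Lemma 1.2 gives $e_\alpha\le(d-1)^n$. We then use $e_\alpha/m_\alpha\le e_\alpha/(e_\alpha+1)$. $\square$

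## 2. Effective exponents

**2.1. Theorem.** *Let $(g_j)$ be a finite family of real polynomials of degree at most $d$ on $\mathbf R^n$, and suppose that $Z=\{\Phi=0\}$ is not empty. For every compact $K$ there is a constant $C$ such that*
$$\operatorname{dist}(x,Z)^{\beta(n,d)}\le C\,\Phi(x)\qquad(x\in K).$$

Call $g_j$ *active* at $x$ if $g_j(x)=\Phi(x)$. Multiplying the $g_j$ by positive constants does not affect the statement. The use of this freedom in the next lemma is borrowed from [Ko].

**2.2. Lemma.** *After a suitable rescaling of the $g_j$, the following holds. For each compact $B$ there are $c,\eta>0$ such that, if $x\in B$ and $0<\Phi(x)<\eta$, every convex combination of the active gradients at $x$ has norm at least $c\,\Phi(x)^{1-1/\beta}$.*

*Proof.* For a set $J$ of $k$ indices, let $Y_J\subset\mathbf C^n$ be the set where the $g_j$, $j\in J$, are equal and nonzero. It is a fibre of the map to $\mathbf C^{k-1}$ given by their ratios, and rescaling changes the fibre. A general fibre is empty or of pure dimension $n-k+1$. Positive vectors are Zariski dense, so we may arrange this for all $J$ at once.

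If $k>n$, then $Y_J$ is finite. For $\eta$ small, such a $J$ cannot be the set of active indices at $x$.

If $k\le n$, each irreducible component $Y$ of $\overline{Y_J}$ is a component of a set defined by $k-1$ equations of degree at most $d$. By Bézout's inequality, $\deg Y\le d^{k-1}$. Apply 1.1 at the zeros of $g$ in the product of $Y\cap B$ with the simplex of weights. This product is compact, so the inequality of 1.1 holds on it uniformly wherever $|g|$ is small. There are finitely many $Y$, and $\kappa_k\le\beta$. $\square$

*Proof of 2.1.* We use a standard variational argument. Take $B=\{x:\operatorname{dist}(x,K)\le1\}$, and put $\psi=\Phi^{1/\beta}$ and $\varepsilon=c/(2\beta)$. It suffices to treat points $x_0\in K$ with $\Phi(x_0)<\eta$ and $\psi(x_0)\le\varepsilon$.

Let $x_1$ minimize $\psi(x)+\varepsilon|x-x_0|$ on $\mathbf R^n$. Then
$$\psi(x_1)\le\psi(x_0),\qquad |x_1-x_0|\le\psi(x_0)/\varepsilon\le1 .$$
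Suppose that $\Phi(x_1)>0$. Let $\xi$ be the point of least norm in the convex hull of the active gradients at $x_1$. In the direction $-\xi/|\xi|$, every active polynomial has derivative at most $-|\xi|$. By 2.2, the one-sided derivative of $\psi$ in this direction is at most $-2\varepsilon$, which contradicts minimality.

So $x_1\in Z$, and $\operatorname{dist}(x_0,Z)\le\psi(x_0)/\varepsilon$. $\square$

**2.3. Corollary.** *We have $L^+(n,d)\le\beta(n,d)$. If $I$ is generated in degree at most $d$ and $\theta_K(f,I)$ is finite, then $\theta_K(f,I)\le\beta(n,d)$.*

*Proof.* The first assertion is immediate. For the second, apply 2.1 to the $\pm g_j$. Near $K$, the function $f$ vanishes on $Z$, so $|f|\le C\operatorname{dist}(\cdot,Z)$. $\square$

**2.4. Corollary.** *Let $g$ be a real or complex polynomial of degree at most $d$. Near each of its zeros, $|\nabla g|\ge c|g|^{1-1/R}$ with $R=(d-1)^n+1$.*

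This is the case $k=1$ of 1.1, restricted to real points if $g$ is real. It uses only the two ingredients from [LT] and [EL] named in 1.0.

**2.5. Remark.** For $n\ge2$ and $d$ large, this value of $R$ is optimal up to a factor $3n$. Put $X_i=x_i^a/x_{i+1}$ and
$$g=x_2\cdots x_n\,x_n^c\,(X_1+\dots+X_{n-1}-A).$$
This is a polynomial of degree $a+c+n-2$.

On the positive orthant, use the coordinates $t=x_1,X_1,\dots,X_{n-1}$. Then $x_2\cdots x_n\,x_n^c=t^\delta\prod X_i^{-e_i}$, with $e_i>0$ and $\delta>ca^{n-1}$. Take $A=\sum e_i-1$. Along the curve $X_i=e_i$ we have $\partial g/\partial x_i=0$ for $i\ge2$. So $g=Ct^\delta$ and $|\nabla g|=C\delta t^{\delta-1}$ there, and any admissible $R$ is at least $\delta$. The choice $a\sim(1-1/n)d$, $c\sim d/n$ gives $\delta\ge d^n/(3n)$ for $d$ large.

## 3. A universal denominator in the real case

**3.0.** The real analogue of the function $\bar\nu_I(f)$ of [LT] is $1/\theta_K(f,I)$. We bound its denominator independently of $f$ and $K$.

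**3.1. Theorem.** *Let $I$ be generated by real polynomials of degree at most $d$ in $n$ variables. Let $f$ be analytic near the compact set $K$, with $0<\theta_K(f,I)<\infty$. If $\theta_K(f,I)=p/q$ in lowest terms, then $p\le(2d-1)^n+1$.*

We use two known facts about a nonconstant polynomial $F$.

(a) There is an identity $b_F(s)F^s=Q(s,x,\partial_x)F^{s+1}$, where $b_F$ is the Bernstein–Sato polynomial. For each root $\rho$ of $b_F$, the number $e^{2\pi i\rho}$ is an eigenvalue of the monodromy on the nearby cycles of $F$ along $F^{-1}(0)\subset\mathbf C^n$ [Ma], [Ka].

(b) Up to shift, the vanishing cycles of $F$ form a perverse sheaf. Its projectivized characteristic cycle is the part over $F^{-1}(0)$ of the exceptional divisor of the blowing-up of the Jacobian ideal [PP, Theorem 2.3 and Corollary 2.4].

**3.2. Lemma.** *If $\deg F\le2d$, the roots of $b_F$ lie in at most $(2d-1)^n+1$ classes modulo $\mathbf Z$.*

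*Proof.* Each eigenvalue other than $1$ on the nearby cycles gives a nonzero direct summand of the perverse sheaf of vanishing cycles. Characteristic cycles are additive, and a nonzero perverse sheaf has a nonzero effective characteristic cycle [Di]. By (b) and 1.2, there are at most $(2d-1)^n$ such summands. Now apply (a). $\square$

*Proof of 3.1.* The function $x\mapsto\theta_{\{x\}}(f,I)$ is upper semicontinuous, and its maximum on $K$ is $\theta=\theta_K(f,I)$. So we may assume that $K=\{x_0\}$. Put $F=\sum g_j^2$. The hypothesis on $\theta$ implies that $F(x_0)=0$ and that neither $F$ nor the germ of $f$ is zero.

By Hironaka's theorem, there is a proper modification $\pi$ of a neighbourhood of $x_0$ on which $F$, $f$ and the Jacobian of $\pi$ are locally monomials times units. Cover $\pi^{-1}(x_0)$ by finitely many such charts, centred on it. For each coordinate $\alpha$ of each chart, let $a_\alpha,b_\alpha,c_\alpha$ be the three exponents, and retain those $\alpha$ with $a_\alpha>0$. Comparing monomials gives
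$$1/\theta=\min_\alpha 2b_\alpha/a_\alpha .$$

Let $\varphi\ge0$ be a test function with sufficiently small support and $\varphi(x_0)>0$. For an integer $N\ge0$, consider
$$\zeta_N(s)=\int F^sf^{2N}\varphi\,dx .$$
For real $s$, this integral converges exactly when $s>-\lambda_N$, where
$$\lambda_N=\min_\alpha\frac{2Nb_\alpha+c_\alpha+1}{a_\alpha}.$$
It tends to $+\infty$ as $s$ decreases to $-\lambda_N$.

Integration by parts in (a) continues $\zeta_N$ meromorphically, with all poles congruent to roots of $b_F$ modulo $\mathbf Z$. Hence $-\lambda_N$ is congruent to such a root.

For $N$ large, $\lambda_N=Nq/p+\text{constant}$. These numbers occupy $p$ distinct classes modulo $\mathbf Z$, and 3.2 concludes. $\square$

## 4. From products of linear forms to polynomial systems

**4.0.** We now turn to lower bounds. This section converts one fixed polynomial of a special shape into systems of large degree.

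**4.1. Definition.** A *model* of type $(m,r,D,\omega)$, with $m\ge2$, is a family of real polynomials
$$\ell_i(y,z)=p_i(z)+\langle v_i,y\rangle\qquad(0\le i\le m,\ y\in\mathbf R^r,\ z\in\mathbf R),$$
with $p_i(0)=1$ and $\deg p_i\le D$, such that $P=\ell_0^m-\ell_1\cdots\ell_m$ has the following properties.

(M1) $P>0$ in a punctured neighbourhood of the origin.

(M2) There is an analytic arc $y(z)$ with $y(0)=0$ and $P(y(z),z)=O(z^\omega)$.

**4.2. Theorem.** *If there is a model of type $(m,r,D,\omega)$, then*
$$\liminf_{d\to\infty}\frac{L(n,d)}{d^n}\ge\frac{\omega}{mD}\quad(n\ge m+r+1),\qquad \liminf_{d\to\infty}\frac{L^+(n,d)}{d^n}\ge\frac{\omega}{mD}\quad(n\ge m+1).$$

We need a definition and two lemmas.

**4.3. Definition.** A *chain of exponent* $\Theta\ge2$ is a list $(F_1,\dots,F_k;F)$ of real polynomials of degree at most $d$ in $x_1,\dots,x_n$, vanishing at $0$, with the following properties.

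(C1) Their common real zeros near $0$ lie in $\{x_1=0\}$.

(C2) For every small $t>0$ there is a point with $x_1=t$ and $x_j=O(t^2)$ for $j\ge2$, at which $F_1=\dots=F_k=0$ and $0<F\le Ct^\Theta$.

For instance, the single polynomial $x_1^d$ is a chain of exponent $d$ in one variable. We call it *trivial*.

**4.4. Lemma.** *(i) Chains of exponents $\Theta,\Theta'$ in $n,n'$ variables can be composed into a chain of exponent $\Theta\Theta'$ in $n+n'$ variables.*

*(ii) If a chain of exponent $\Theta$ involves $x_1$ only through $x_1^2$, then $L(n,d)\ge\Theta$.*

*Proof.* (i) This is a variant of a remark of Pemantle recorded in [Ko]. Given $(F_i;F)$ in $x$ and $(G_j;G)$ in $x'$, take the list $(F_i,\ F-x_1',\ G_j;\ G)$. At a common zero near $0$, we get first $x_1'=0$ and then $x_1=0$. For (C2), use the point of the second chain with parameter $t'=F\in(0,Ct^\Theta]$.

(ii) Replace $x_1^2$ everywhere by $x_1^2+\dots+x_n^2$. The degrees do not increase. By (C1), the origin becomes an isolated zero. In (C2), replace $x_1=t$ by $(t^2-\sum_{j\ge2}x_j^2)^{1/2}$. This gives points of norm $t$ at which all the new polynomials are $O(t^\Theta)$. $\square$

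**4.5. Lemma.** *Consider a model of type $(m,r,D,\omega)$ and integers $b\ge1$, $c\ge2$, $e\ge cD$. Put $a=mb+1$. Suppose that $d\ge\max(a,e+1)$, and that either $d\ge m+e$ or $\ell_m=1$. Then there is a chain in $n=m+r+1$ variables of exponent*
$$\Theta=\omega\,c\,e^r\,b\,a^{m-1}.$$
*If $b$ is even, this chain involves $x_1$ only through $x_1^2$.*

*Proof.* Substitute
$$y_j=x_{m+j}^e-x_{m+j+1}\quad(1\le j\le r),\qquad z=x_n^c .$$
The $\ell_i$ become polynomials of degree at most $e$ in $x_{m+1},\dots,x_n$. Put
$$\begin{aligned}
F_1&=x_2\ell_1-x_1^{mb},\\
F_i&=x_{i+1}\ell_i-x_i^{a}\qquad(2\le i\le m-1),\\
F_m&=x_{m+1}\ell_0-(x_1\cdots x_m)^b,\\
F&=x_m^a-x_{m+1}^m\ell_m .
\end{aligned}$$
All have degree at most $d$.

Consider a point near $0$ with $x_1\ne0$ and $F_1=\dots=F_m=0$. There $x_2,\dots,x_{m+1}$ are nonzero. Multiplying the first $m-1$ equations and cancelling gives
$$x_m\ell_1\cdots\ell_{m-1}=(x_1\cdots x_{m-1})^{mb}.$$
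The equation $F_m=0$ then gives $x_{m+1}^m\ell_0^m=x_m^a\ell_1\cdots\ell_{m-1}$. Therefore
$$\ell_0^m\,F=x_m^a\,P(y,z).\tag{4.5.1}$$

If also $F=0$, then (M1) gives $y=0$ and $z=0$. These imply successively $x_n=0,\dots,x_{m+1}=0$, a contradiction. This proves (C1).

For (C2), take $\tau>0$ small. Put $x_n=\tau^{1/c}$ and, for $j=r,\dots,1$,
$$x_{m+j}=\big(x_{m+j+1}+y_j(\tau)\big)^{1/e},$$
where $y(\tau)$ is the arc of (M2). Since $y(\tau)=O(\tau)$ and $c\ge2$, these numbers are positive, and $x_{m+1}\sim\tau^{1/(ce^r)}$. At this point $(y,z)=(y(\tau),\tau)$, so all the $\ell_i$ tend to $1$.

The equations $F_1=\dots=F_{m-1}=0$ give $x_i=u_i(\tau)x_1^{w_i}$ for $i\le m$, with $u_i\to1$ and
$$w_1=1,\qquad w_i=mb\,a^{i-2}\ \ (i\ge2),\qquad w_1+\dots+w_m=a^{m-1}.$$
The equation $F_m=0$ then determines $x_1=t>0$ continuously in $\tau$, with $t^{ba^{m-1}}\sim x_{m+1}$. So $t$ takes all small positive values, the other coordinates are $O(t^2)$, and $\tau\sim t^{ce^rba^{m-1}}$. By (4.5.1), (M1) and (M2), we have $0<F\le C\tau^\omega$. $\square$

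*Proof of 4.2.* **Equations.** In 4.5, let $b$ be the largest even integer with $mb+1\le d$, and take $e=d-m$ and $c=\lfloor e/D\rfloor$. Then $\Theta\sim\omega d^{m+r+1}/(mD)$ as $d\to\infty$. Compose on the right with trivial chains to reach $n$ variables, and apply 4.4(ii).

**Inequalities.** We use only $x_1,\dots,x_{m+1}$. Take
$$b=\lfloor(d-2m-1)/m\rfloor,\qquad a=mb+1,\qquad c=\lfloor(d-2m)/D\rfloor,\qquad z=x_{m+1}^c .$$
Define
$$X_0=\frac{(x_1\cdots x_m)^b}{x_{m+1}},\quad X_1=\frac{x_1^{mb}}{x_2},\quad X_i=\frac{x_i^a}{x_{i+1}}\ \ (2\le i<m),\quad X_m=\frac{x_m^a}{x_{m+1}^m}.$$
These satisfy $X_0^m=X_1\cdots X_m$ identically.

Let $\Pi\subset\mathbf R^{m+1}$ be the image of $y\mapsto(\langle v_i,y\rangle)_i$. Fix a small $\varepsilon>0$ and impose two sets of conditions.

1. Impose linear equations expressing $X-p(z)\in\Pi$, each multiplied by $x_2\cdots x_m\,x_{m+1}^m$.
2. For $0\le i<m$, writing $X_i=A_i/B_i$ as above, impose $\pm(A_i-B_i)\le\varepsilon B_i$.

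All the polynomials have degree at most $d$.

By the second set of conditions, a solution is either the origin or has all coordinates nonzero. Suppose the latter holds at a solution near $0$. Then all the $X_i$ are close to $1$, so $X=\ell(y,z)$ with $(y,z)$ small. Hence $P(y,z)=0$, and (M1) gives $z=0$, a contradiction. So the origin is an isolated zero of $\Phi$.

Now take $x_{m+1}=\tau^{1/c}$, and solve $X_i=\ell_i(y(\tau),\tau)$ for $0\le i<m$, as in 4.5. The second set of conditions holds, and
$$X_m-\ell_m=P/(\ell_1\cdots\ell_{m-1})=O(\tau^\omega).$$
So $\Phi=O(x_1^{\omega cba^{m-1}})$, and $\omega cba^{m-1}\sim\omega d^{m+1}/(mD)$.

Finally, adding a variable $x_0$ with the equation $x_1=x_0^d$ keeps the zero isolated and multiplies this lower bound by $d$. This step can be repeated. $\square$

## 5. Two models

**5.0.** By 4.2, we want models with $\omega>mD$. In the first one, $\omega$ is exponential in $m$. The second has the small value $m=3$.

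**5.1. Proposition.** *For $j\ge2$ and $m\ge2j$, there is a model of type $(m,\,j-2,\,2,\,2^{j+1})$. If $m>2j$, it has $\ell_m=1$.*

*Proof.* Take $y=(s_3,\dots,s_j)$ and put
$$s_1=z,\qquad s_2=\tfrac12z^2-s_3-\dots-s_j,\qquad s_{j+1}=0 .$$
Let $\ell_1,\dots,\ell_{2j}$ be the polynomials $1+s_{i+1}\pm s_i$ for $1\le i\le j$. Let $\ell_0$ and all the remaining $\ell_i$ be $1$. Then
$$P=1-Q_1\cdots Q_j,\qquad Q_i=(1+s_{i+1})^2-s_i^2 .$$
The quadratic terms telescope in the sum:
$$Q_1+\dots+Q_j=j+2(s_2+\dots+s_j)-s_1^2=j .\tag{5.1.1}$$

Near the origin the $Q_i$ are positive. By the inequality of the means, $P\ge0$, with equality only if every $Q_i$ equals $1$. That forces successively $s_j=0,\ s_{j-1}=0,\dots,s_1=0$. This proves (M1).

For (M2), define $\sigma_1=z$ and $\sigma_{i+1}=\sqrt{1+\sigma_i^2}-1$. Then $\sigma_i=O(z^{2^{i-1}})$. Summing the relations $2\sigma_{i+1}+\sigma_{i+1}^2=\sigma_i^2$ for $i<j$ gives
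$$2(\sigma_2+\dots+\sigma_j)=z^2-\sigma_j^2 .$$
Take $s_i=\sigma_i$ for $3\le i\le j$. Then $s_2=\sigma_2+\sigma_j^2/2$, so $Q_i-1=O(z^{2^j})$ for every $i$. By (5.1.1), the linear term in the expansion of $\prod(1+(Q_i-1))$ vanishes. Hence $P=O(z^{2^{j+1}})$. $\square$

**5.2. Proposition.** *There is a model of type $(3,1,3,10)$.*

*Proof.* We use a plane cubic having contact of order $10$ with a quartic of class $3$. On $\mathbf R^3$, consider
$$\begin{aligned}
\Gamma&=u_2(u_1^2-6u_1u_2+7u_2^2)-u_0^2(u_1-4u_2),\\
q(z)&=(z,\ 1+3z^2,\ z^2-z^4),\\
h_z&=-2z(1+z^2)u_0+z^2u_1+u_2 .
\end{aligned}$$
Direct expansion gives
$$\Gamma(q(z))=3z^{10}-7z^{12},\qquad h_z(q(z))=h_z(q'(z))=0 .\tag{5.2.1}$$

**A normal form for $\Gamma$.** The cubic $\Gamma=0$ is smooth, since $(u_1-4u_2)\,u_2\,(u_1^2-6u_1u_2+7u_2^2)$ has four distinct roots. Like every smooth real cubic, it has three real flexes, and they are collinear. Let $Y_0$ define their line, and let $Y_1,Y_2,Y_3$ define the tangents at them.

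The point $q(0)$ is not a flex, because $\Gamma=-u_0^2u_1$ on its tangent $u_2=0$. So we may normalize by $Y_i(q(0))=1$. The forms $Y_1Y_2Y_3$ and $Y_0^3$ cut the same divisor on the cubic and agree at $q(0)$. Hence
$$Y_1Y_2Y_3-Y_0^3=\epsilon\,\Gamma,\qquad\epsilon\ne0 .$$
The $Y_i$ span the dual of $\mathbf R^3$, because the cubic is smooth.

For $X\in\mathbf R^4$, put $T(X)=X_1Y_1+X_2Y_2+X_3Y_3-3X_0Y_0$. Differentiating the normal form at $q(0)$ gives $T(1,1,1,1)=\epsilon u_2=\epsilon h_0$. So $Y_1+Y_2+Y_3=3Y_0$ on the plane $u_2=0$. The inequality of the means gives $\epsilon\Gamma\le0$ on this plane near $q(0)$, and therefore $\epsilon>0$.

**The model.** The map $T$ is surjective; let $v$ span its kernel. Choose a polynomial map $p$ of degree at most $3$ with $T(p(z))=\epsilon h_z$ and $p(0)=(1,1,1,1)$. Put $\ell=p(z)+yv$, and define
$$t_i=\frac{\ell_i\,Y_i(q(z))}{\ell_0\,Y_0(q(z))},\qquad R(z)=\frac{Y_1Y_2Y_3}{Y_0^3}(q(z))=1+3\epsilon z^{10}+O(z^{11}).$$
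By (5.2.1), $t_1+t_2+t_3=3$. Also
$$P=\ell_0^3\,\big(1-t_1t_2t_3/R(z)\big).\tag{5.2.2}$$

Near the origin $t_1t_2t_3\le1$, so $P>0$ when $z\ne0$. When $z=0$, we have $P\ge0$, with equality only if $\ell_0=\ell_1=\ell_2=\ell_3$. This forces $y=0$, since $(1,1,1,1)\notin\ker T$. This proves (M1).

For (M2), let $X(z)$ have coordinates $1/Y_i(q(z))$. The linear form $T(X(z))$ vanishes on $q(z)$, and on $q'(z)$ it takes the value $R'/R=O(z^9)$. The vectors $q(0)$ and $q'(0)$ are independent. So (5.2.1) gives
$$T(X(z))=\mu(z)\,\epsilon h_z+O(z^9)$$
with $\mu$ analytic and $\mu(0)=1$.

Hence there is an analytic $y(z)$, with $y(0)=0$, such that $\ell(y(z),z)=X(z)/\mu(z)+O(z^9)$. On this arc $t_i=1+O(z^9)$. Since $\sum t_i=3$, we get $t_1t_2t_3=1+O(z^{18})$. By (5.2.2), $P=O(z^{10})$. $\square$

## 6. Exponents greater than $d^n$

**6.1. Theorem.**

*1) We have $\liminf_{d\to\infty}L^+(n,d)/d^n\ge10/9$ for $n\ge4$, and $\liminf_{d\to\infty}L(n,d)/d^n\ge10/9$ for $n\ge5$.*

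*2) For $n\ge5$,*
$$\liminf_{d\to\infty}\frac{L^+(n,d)}{d^n}\ge\frac{2^{n/2}}{2n},\qquad \liminf_{d\to\infty}\frac{L(n,d)}{d^n}\ge\frac{2^{n/3}}{n+1}.$$

*3) For each $d\ge10$ there are $c_d>0$ and $\gamma_d>1$ such that $L(n,d)\ge c_d(\gamma_d\,d)^n$ for all $n$. Moreover, $\gamma_d\to2^{1/3}$ as $d\to\infty$.*

*Proof.* 1) Apply 4.2 to the model 5.2.

2) The model 5.1 with $m=2j$ has $\omega/(mD)=2^{j-1}/j$. Apply 4.2 with $j=\lfloor(n-1)/2\rfloor$ for $L^+$, and with $j=\lfloor(n+1)/3\rfloor$ for $L$.

3) Take $j=\lfloor d/2\rfloor-1$ and $m=d-1>2j$ in 5.1. Apply 4.5 with $b=1$, $a=d$, $e=d-1$ and $c=\lfloor(d-1)/2\rfloor$. We obtain a chain in $n_d=d+j-2$ variables, of exponent $\rho_d\,d^{n_d}$, where
$$\rho_d=\frac{2^{j+1}c}{d^2}\Big(1-\frac1d\Big)^{j-2}.$$
Here $\rho_{10}=1.0368$ and $\rho_{11}=16000/14641$. For $d\ge12$ we have $\rho_d\ge2^jc/d^2$. This last quantity equals $160/144$ for $d=12$ and $192/169$ for $d=13$, and it increases when $d$ is replaced by $d+2$. So $\rho_d>1$ for all $d\ge10$.

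Start with the one-variable chain $x_1^{d'}$, where $d'\in\{d-1,d\}$ is even. Compose it with $\lfloor(n-1)/n_d\rfloor$ copies of the chain above, and then with trivial chains to reach $n$ variables. By 4.4,
$$L(n,d)\ge(1-1/d)\,\rho_d^{\,n/n_d-1}\,d^n .$$
Put $\gamma_d=\rho_d^{1/n_d}$. Its limit follows from $\log\rho_d\sim\frac d2\log2$ and $n_d\sim\frac{3d}2$. $\square$

**6.2. Example.** For $d=10$, the chain has twelve variables. Put
$$s_1=x_{12}^4,\quad s_3=x_{10}^9-x_{11},\quad s_4=x_{11}^9-x_{12},\quad s_2=\tfrac12s_1^2-s_3-s_4,\quad s_5=0 .$$
Let $\ell_1,\dots,\ell_8$ be the polynomials $1+s_{i+1}\pm s_i$ for $1\le i\le4$. Let $I$ be generated by
$$x_2\ell_1-x_1^9,\qquad x_{i+1}\ell_i-x_i^{10}\ \ (2\le i\le8),\qquad x_{10}-x_1\cdots x_9,\qquad x_9^{10}-x_{10}^9 .$$
These polynomials have degree at most $10$. The function $x_1$ vanishes on their real zero set near $0$, so $\theta_{\{0\}}(x_1,I)$ is finite. Nevertheless
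$$\theta_{\{0\}}(x_1,I)\ge32\cdot4\cdot9^2\cdot10^8=1.0368\cdot10^{12}>10^{12}.$$

## 7. Recapitulatory theorem

**7.1. Theorem.** *Let $(g_j)$ be a finite family of real polynomials of degree at most $d$ in $n$ variables. Let $I$ be the ideal they generate, and let $K\subset\mathbf R^n$ be compact.*

*1) If $f$ is analytic near $K$ and $0<\theta_K(f,I)<\infty$, then $\theta_K(f,I)=p/q$ with*
$$p\le(2d-1)^n+1,\qquad p/q\le\beta(n,d).$$

*2) If $Z=\{x:g_j(x)\le0\text{ for all }j\}$ is not empty, then on $K$*
$$\operatorname{dist}(x,Z)^{\beta(n,d)}\le C\max(0,\max_jg_j(x)).$$

*Moreover:*

*A) For $n\le2$, the bound $\beta(n,d)=d^n$ is optimal.*

*B) The bound $d^n$ is false for each $n\ge4$ when $d$ is large. For equations with an isolated real zero, it is false for each $n\ge5$ when $d$ is large.*

*C) For each $d\ge10$ and all $n$,*
$$c_d\,\gamma_d^{\,n}\le\frac{L(n,d)}{d^n}\le\frac{L^+(n,d)}{d^n}\le2^{n-1},\qquad\gamma_d>1 .$$
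*Thus the ratio of the optimal real bound to the optimal complex bound is $e^{\Theta(n)}$.*

*Proof.* Assertion 1) is 3.1 together with 2.3, and 2) is 2.1. Assertion A) follows from 0.1 and the usual example. Assertions B) and C) follow from 6.1 and 2.3. $\square$

## Complement: what remains open

We have not decided whether $L^+(3,d)=d^3$, nor whether $L(n,d)=d^n$ for $n=3,4$. Our examples do not reach the degrees $2\le d\le9$.

The base of the exponential excess is also undetermined. For large $d$, it lies between $\sqrt2$ and $2$ for inequalities, and between $2^{1/3}$ and $2$ for equations. By 4.2, any family of models with $\omega/D=2^{m-o(m)}$ would show that $2$ is the correct base for inequalities.
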